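\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue,hypertexnames=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{invariant}{Invariant}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bE}{\bar{E}}
\newcommand{\bM}{\bar{M}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\In}{In}

\title{Query-Efficient Auction Algorithms for\\ Exact Weighted Matroid Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matroid intersection generalizes bipartite matching, and its complexity is
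usually measured in independence queries. For $n$ elements and solutions of size
at most $r$, the best known exact algorithm for the unweighted problem makes
$\tO(nr^{3/4})$ queries [Bli21]. It builds on the first subquadratic algorithm,
due to Blikstad, van den Brand, Mukhopadhyay and Nanongkai [BBMN21], who asked
whether the \emph{weighted} problem can also be solved with subquadratically many
queries. They also left open the complexity of their main subroutine,
reachability in the exchange graph, for which they used $\tO(n\sqrt r)$ queries.
Tu [Tu22] later solved the weighted problem with $\tO(nr^{3/4}\log W)$ queries to
the stronger rank oracle, where $W$ bounds the weights.

We settle both questions. We give a Las Vegas algorithm that finds a maximum
weight common independent set with $\tO(nr^{2/3}\log W)$ independence queries in
expectation. This improves the best known bound even for unit weights. With a
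rank oracle, the bound becomes $\tO(n\sqrt r\log W)$. The algorithm carries the
round-based weighted auction of Liu, Ke and Khuller [LKK23] over to matroids, and
serves the few bidders that remain by augmenting paths. To find these paths, we
show that reachability in the exchange graph takes only $\tO(n)$ queries, which
is optimal up to logarithmic factors, and that all distances up to $\Delta$ take
$\tO(n\sqrt{\Delta+1})$ queries.
\end{abstract}

\section{Introduction}\label{sec:intro}

Bipartite matchings, arborescences and packings of spanning trees are all common
independent sets of two matroids. Finding such a set of maximum size or weight
has been a central task in combinatorial optimization since the work of
Edmonds~\cite{Edm70,Fra81,Cun86,Sch03}. A general matroid has no short
description, so an algorithm accesses it by asking whether chosen sets are
independent. We count these \emph{independence queries}. Throughout, $n$ is the
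size of the ground set, $r$ is the maximum size of a common independent set, and
$\tO(\cdot)$ hides factors polylogarithmic in $n$.

Cunningham's bound of $O(nr^{3/2})$ for the unweighted problem~\cite{Cun86} stood
for almost thirty years. It was followed by $\tO(n^2)$~\cite{LSW15} and
$\tO(nr)$~\cite{CLS19,Ngu19}. The obstacle to further progress is an asymmetry in
the exchange graph. An element outside the current solution can locate an
exchange partner by binary search, whereas an element inside it may have to try
the candidates one by one. Blikstad, van den Brand, Mukhopadhyay and
Nanongkai~\cite{BBMN21} isolated this difficulty as a reachability problem. They
solved it with $\tO(n\sqrt r)$ queries, a bound they conjectured to be tight for
$r=\Theta(n)$, and obtained the first subquadratic algorithm. They asked for a
subquadratic algorithm in the weighted case as well.

Auctions offer a way around the asymmetry, since one scan of the ground set can
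serve many bidders at once. In the matching auction of Assadi, Liu and
Tarjan~\cite{ALT21}, a round consists of a single maximal matching between
unmatched bidders and the items they demand. Liu, Ke and Khuller~\cite{LKK23}
made this work with weights. Their analysis tracks two potentials, the total
price of the items and the total utility available to the bidders. A bidder who
wins an item raises the first. A bidder who wins nothing lowers the second,
because maximality forces everything it demanded to become more expensive.

We apply this argument inside each scale of an exact algorithm for weighted
matroid intersection. For any $d$, it leaves only $O(r/d)$ bidders unserved after
$O(d^2)$ rounds of $O(n)$ queries. Each of these bidders then needs a shortest
augmenting path. Our main technical result finds the paths at a total cost of
$\tO(n(r/d+\sqrt r))$ queries. The choice $d\approx r^{1/3}$ balances the two
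parts.

\paragraph{Summary of Results}
The two theorems below are proved in Sections~\ref{sec:auction}
and~\ref{sec:search}, respectively. All our algorithms are Las Vegas: the output
is always correct, and the bounds hold in expectation.

\begin{theorem}[Weighted Matroid Intersection]\label{thm:main}
Given two matroids on $n$ elements and weights in $\{0,1,\dots,W\}$, where
$W\ge2$, a maximum weight common independent set can be found with
$\tO(nr^{2/3}\log W)$ independence queries. It can also be found with
$\tO(n\sqrt r\log W)$ rank queries.
\end{theorem}

For $r=\Theta(n)$, all earlier algorithms we know of with polylogarithmic
dependence on $W$ use at least quadratically many independence queries. Ours uses
$\tO(n^{5/3}\log W)$. For unit weights, Theorem~\ref{thm:main} improves
Blikstad's randomized bound of $\tO(nr^{3/4})$~\cite{Bli21}. For rank queries, it
improves Tu's bound~\cite{Tu22} and matches the unweighted bound of~\cite{CLS19}
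up to logarithmic factors.

The second theorem is stated for \emph{probe graphs}, which are defined in
Section~\ref{sec:models}. They include exchange graphs, where a probe is one
independence query, and the reachability model of~\cite{BBMN21}.

\begin{theorem}[Searching the Exchange Graph]\label{thm:search}
In a probe graph on $N$ vertices, $O(N\log^7N)$ probes suffice to find all
vertices reachable from a given set, together with paths to them. If the arcs
have separable nonnegative integer lengths, then $\tO(N\sqrt{\Delta+1})$ probes
suffice to find all distances from a given set that are at most $\Delta$.
\end{theorem}

Reachability needs $\Omega(N)$ probes, since any vertex could hold the only arc
to the target, visible only to probes at that vertex. The first bound is
therefore tight up to logarithmic factors, and it refutes the conjectured
$N^{3/2}$ barrier.

Our results have three limitations. They use randomness, so they do not improve
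the deterministic bounds of~\cite{Bli21,Tu22}. They bound queries; the remaining
computation is polynomial, but we do not optimize it. Finally, they do not reach
$\tO(n\sqrt r)$ independence queries. The auction is the only step that exceeds
this budget.

\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
\toprule
Oracle & Problem & Previous Results & Our Results\\
\midrule
Independence & weighted & $\tO(n^2\log W)$ \cite{LSW15} & $\tO(n^{5/3}\log W)$\\
 & unweighted & $\tO(n^{7/4})$ \cite{Bli21} & $\tO(n^{5/3})$\\
 & one augmenting path & $\tO(n^{3/2})$ \cite{BBMN21} & $\tO(n)$\\
Rank & weighted & $\tO(n^{7/4}\log W)$ \cite{Tu22} & $\tO(n^{3/2}\log W)$\\
\bottomrule
\end{tabular}
\caption{Query bounds for exact matroid intersection when $r=\Theta(n)$.}
\end{table}

\paragraph{Recent Work on Matroid Auctions}
Blikstad and Tu~\cite{BT25} introduced a batched auction for matroid
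intersection. Huang and Kobayashi~\cite{HK26} gave an auction that finds a
$(1-\eps)$-approximation with $\tO(n/\eps^2)$ independence queries, and
Terao~\cite{Ter26} obtained such a bound with weights. Our auction is close in
spirit to theirs. We give a separate analysis because an exact weighted algorithm
must start from inherited prices and end with a nearly optimal dual solution. For
unit weights, the algorithm of~\cite{HK26} could replace our auction. There, the
improvement over~\cite{Bli21} depends on Theorem~\ref{thm:search}.

\subsection{Other Related Works}

\paragraph{Weighted Matroid Intersection}
Weight splitting is due to Frank~\cite{Fra81}. Following an auction~\cite{Ber81}
by shortest augmenting paths in every scale is a strategy of Orlin and
Ahuja~\cite{OA92}. It was developed for matroids by Fujishige and
Zhang~\cite{FZ95} and by Shigeno and Iwata~\cite{SI95}, and it underlies Tu's
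algorithm~\cite{Tu22}. Our scaling loop and augmentation step follow these works.

\paragraph{Directed Decompositions}
Our search uses directed low-diameter decompositions, introduced by Bernstein,
Nanongkai and Wulff-Nilsen~\cite{BNW22}. Ashvinkumar et al.~\cite{ABC24} showed
how to compute one from a few multi-source searches, and
Algorithm~\ref{alg:decompose} is a variant of their construction. Such
decompositions have been used to reduce distance problems to acyclic
graphs~\cite{AHW25,HJS26}. Visiting a cluster only while its distances are being
settled is reminiscent of Thorup's component hierarchy~\cite{Tho99}. Our
contribution is to combine these tools so that they overcome the asymmetry of
independence queries.

\paragraph{Lower Bounds}
Harvey~\cite{Har08} showed that deterministic algorithms need $(\log_23)n-o(n)$
queries. We know of no lower bound of the form $n^{1+\Omega(1)}$.

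\paragraph{Unweighted to Weighted Transformations}
Known reductions to the unweighted problem either depend polynomially on $W$ or
lose a factor $1-\eps$ in the objective~\cite{HKK19,DG26}. Hence they do not
derive Theorem~\ref{thm:main} from its unweighted case.

\section{Preliminaries}\label{sec:prelims}

The input matroids are $M_1$ and $M_2$, with ground set $E$. We write
$c(X)=\sum_{e\in X}c(e)$, and $\one_X$ is the indicator vector of $X$.
Inequalities between vectors hold coordinatewise. A base is \emph{$c$-maximum} if
no base has larger $c$-weight. Table~\ref{tab:notation} collects the recurring
symbols.

\begin{table}[htb]
\centering
\begin{tabular}{cl}
\toprule
Symbol & Meaning\\
\midrule
$\rho$ & rank of both matroids after preprocessing, $r\le\rho\le2r$\\
$\Phi_M(c)$ & maximum $c$-weight of a base of $M$; $\Phi_i$ means $\Phi_{M_i}$\\
$M^c$ & matroid whose bases are the $c$-maximum bases of $M$\\
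$p,\ u$ & prices and utilities\\
$\bar e,\ d$ & outside option of element $e$, and its penalty\\
$(a,b,S_1,S_2)$ & a state, with deficit $f$ and value $\Psi$\\
$g(x)$ & distance label of vertex $x$\\
\bottomrule
\end{tabular}
\caption{Notation.}\label{tab:notation}
\end{table}

We use three standard facts about a matroid $M$ with weights $c$; see
\cite[Chapters 39--41]{Sch03}. For a set $X$, let $X_\lambda$ and $X_{>\lambda}$
be its elements of weight equal to $\lambda$ and greater than $\lambda$.

\begin{enumerate}
\item[(M1)] The $c$-maximum bases are the bases of a matroid $M^c$. A set $X$ is
independent in $M^c$ if and only if, for every $\lambda$, the set $X_\lambda$ is
independent in the contraction $M/E_{>\lambda}$. If $B$ is $c$-maximum, then
$B_{>\lambda}$ spans $E_{>\lambda}$.
\item[(M2)] A base $B$ is $c$-maximum if and only if $c(x)\ge c(y)$ whenever
$B-x+y$ is a base.
\item[(M3)] Let $B$ be a base, and let $x_1,\dots,x_k\in B$ and
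$y_1,\dots,y_k\notin B$ be distinct. Suppose that every $B-x_i+y_i$ is a base and
that no $B-x_i+y_j$ with $i<j$ is a base. Then replacing all the $x_i$ by all the
$y_i$ gives a base.
\end{enumerate}

\begin{lemma}\label{lem:matroid}
Let $c$ be an integer weight vector.
\begin{enumerate}
\item[(a)] For every set $Z$, we have
$\Phi_M(c+\one_Z)=\Phi_M(c)+\rank_{M^c}(Z)$.
\item[(b)] If $X$ is independent in $M^c$, $c'\le c$, and $c'=c$ on $X$, then $X$
is independent in $M^{c'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), sort by decreasing $c$ and break ties in favor of $Z$. By integrality,
this order is also nonincreasing in $c+\one_Z$. The greedy base is therefore
maximum for both vectors. It follows that it contains as many elements of $Z$ as
any $c$-maximum base does. Part (b) follows from (M1), since passing from $c$ to
$c'$ preserves each $X_\lambda$ and can only shrink $E_{>\lambda}$.
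\end{proof}

\subsection{Query Model Definitions}\label{sec:models}

\paragraph{Independence and rank oracles}
An independence query asks whether a set is independent in $M_1$ or in $M_2$. A
rank query returns its rank, and so can simulate an independence query.

\paragraph{Probe graphs}
A \emph{probe graph} is a directed graph with a known set $V$ of $N\ge2$ vertices
and unknown arcs of two types. A \emph{probe} at a vertex $x$ names a set
$X\subseteq V$ and asks one of two questions:
\begin{center}
Is there a type 1 arc from $X$ to $x$?\qquad
Is there a type 2 arc from $x$ to $X$?
\end{center}
Each arc can thus be searched for from only one of its ends. The model
of~\cite{BBMN21} is the bipartite case in which all probes are made at one side.

Arc lengths are \emph{separable} if there are known integer vectors
$\alpha_i,\beta_i$ such that each type $i$ arc $(x,y)$ has length
$\ell(x,y)=\alpha_i(x)+\beta_i(y)$. Lengths of arcs are always nonnegative.
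Reversing all arcs gives a probe graph with the types exchanged. Induced
subgraphs and the subgraph of zero-length arcs are also probe graphs: before
probing, remove the ineligible vertices from $X$.

\section{An Auction Algorithm for Exact Weighted Matroid Intersection}
\label{sec:auction}

This section proves Theorem~\ref{thm:main}, using the search procedures of
Section~\ref{sec:search} as subroutines.

\paragraph{Input Specifications}
We first reduce to finding a maximum weight common \emph{base}. Greedily compute
a maximal common independent set, and let $\rho$ be twice its size. Then
$r\le\rho\le2r$, and we may assume $\rho>0$. Add $\rho$ dummy elements of weight
zero. In each matroid, declare a set independent if it has at most $\rho$
elements and its original elements are independent. Both matroids now have rank
$\rho$, and the dummies form a common base. Every common independent set extends
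to a common base of the same weight. The new ground set, still called $E$, has at
most $3n$ elements, and a query to a new matroid costs at most one original
query.

\begin{definition}[State]\label{def:state}
A \emph{state} for integer weights $w$ is a tuple $(a,b,S_1,S_2)$, where $a$ and
$b$ are integer vectors with $w\le a+b\le w+\one_E$, the set $S_1$ is an
$a$-maximum base of $M_1$, and $S_2$ is a $b$-maximum base of $M_2$. Its
\emph{deficit} is $f=|S_1\setminus S_2|$. Its \emph{value} is
$\Psi=a(S_1)+b(S_2)$.
\end{definition}

The definition immediately gives the following.

\begin{observation}\label{obs:dual}
Every state and every common base $B$ satisfy $\Psi\ge w(B)$. If the deficit is
zero, then $S_1$ is a common base with $w(S_1)\ge\Psi-\rho$.
\end{observation}

Multiply the input weights by $\rho+1$. Distinct weights of common bases now
differ by more than $\rho$, so a state of deficit zero gives an optimal solution.
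We introduce the bits of the weights one at a time, starting with the most
significant. For $w=0$, the dummy base and $a=b=0$ form a state of deficit zero.
It remains to perform $O(\log(rW))$ \emph{scales}. Each scale turns a state of
deficit zero for $\lfloor w/2\rfloor$ into one for $w$.

\subsection{Detailed Algorithm}

Fix a scale, and let $(a',b',B_0,B_0)$ be the inherited state. The initial prices
and utilities are
\[
p_0=2b',\qquad u_0=w-p_0.
\]
The matroid $M_1$ plays the role of the bidders, and $M_2$ that of the items.

To keep prices from rising too far, we give each $e\in E$ an \emph{outside
option} $\bar e$. Let $\bE$ be the set of these options, and let $\bM_1$ be $M_1$
with each $\bar e$ added as a parallel copy of $e$. An outside option uses no
item, but it carries an integer penalty $d\ge1$. The auction maintains prices $p$
on $E$ and a set $S\subseteq E\cup\bE$ of winning bids. These determine the
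utilities
\begin{equation}\label{eq:utility}
u(e)=w(e)-p(e)+\one_S(e),\qquad u(\bar e)=u_0(e)-d\qquad(e\in E).
\end{equation}
The bonus $\one_S(e)$ is the slack within which a winning bidder remains happy.
We also maintain a base $T$ of $M_2$. Its elements outside $S$ represent unsold
items.

A round of Algorithm~\ref{alg:auction} selects a maximal set $A$ of compatible
new bids. Independence in $\bM_1^u$ expresses that the bids are in demand, and
independence in $M_2^p$ that they can be served together. Everything spanned by
the new bids in $M_2^p$ becomes one unit more expensive, and displaced bids are
dropped. For bipartite matching, $A$ is a maximal matching in the demand graph.

\begin{algorithm}[htb]
\caption{Auction for One Scale}\label{alg:auction}
\begin{algorithmic}[1]
\State $p\gets p_0$, $S\gets\emptyset$, $T\gets B_0$. Throughout, $u$ is given
by~\eqref{eq:utility}.
\While{$\rho-|S|>\rho/d$}
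\State Find a maximal $A\subseteq(E\cup\bE)\setminus S$ with $S\cup A$
independent in $\bM_1^u$ and $A\cap E$ independent in $M_2^p$.
\State Let $Y$ be the span of $A\cap E$ in $M_2^p$.
\State Using elements of $T$, extend $A\cap E$ to a base $T'$ of $M_2^p$.
\State $S\gets A\cup(S\cap\bE)\cup(S\cap T')$, \ $T\gets T'$, \ $p\gets p+\one_Y$.
\EndWhile
\State Set $a\gets u|_E$, $b\gets p$, $S_2\gets T$, and extend $S\cap E$ to a
base $S_1$ of $M_1^a$.
\State \Return $(a,b,S_1,S_2)$.
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:repair} removes the remaining deficit. The \emph{exchange
graph} of a state has vertex set $E$ and the following arcs:
\begin{itemize}
\item a type 1 arc $(x,y)$ of length $a(x)-a(y)$, if $x\in S_1$, $y\notin S_1$,
and $S_1-x+y$ is a base of $M_1$;
\item a type 2 arc $(y,x)$ of length $b(x)-b(y)$, if $x\in S_2$, $y\notin S_2$,
and $S_2-x+y$ is a base of $M_2$.
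\end{itemize}
The lengths are separable, and they are nonnegative by (M2). The elements of
$S_1\setminus S_2$ are \emph{sources} and have no incoming arcs. Those of
$S_2\setminus S_1$ are \emph{sinks} and have no outgoing arcs. A \emph{shortcut}
of a simple path is an arc from one of its vertices to a vertex at least two
positions later.

\begin{algorithm}[htb]
\caption{Removing the Deficit}\label{alg:repair}
\begin{algorithmic}[1]
\While{$S_1\ne S_2$}
\State Let $\dist$ denote distance from the sources, and let $\Delta$ be the
least distance of a sink.
\State Compute $\pi(e)=\min\{\dist(e),\Delta\}$ for all $e$. Set $a\gets a+\pi$
and $b\gets b-\pi$.
\State In the new subgraph of zero-length arcs, find a source--sink path without
shortcuts.
\State Apply its type 1 exchanges to $S_1$ and its type 2 exchanges to $S_2$.
\EndWhile
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

\paragraph{Approach}
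The initial prices give a dual value within $O(\rho)$ of $w(B_0)$, and the
auction preserves this property. We use it twice. Every outside option taken
lowers the dual bound by $d$, so few are taken. Every unit of distance in
Algorithm~\ref{alg:repair} lowers the value by the current deficit, so most paths
are short. The number of auction rounds is bounded by the two-potential argument
of~\cite{ALT21,LKK23}, with ranks in place of numbers of bidders.

\paragraph{Detailed Analysis}
We begin with the inherited prices.

\begin{lemma}\label{lem:warm}
The base $B_0$ is $p_0$-maximum in $M_2$, and
$\Phi_1(u_0)+\Phi_2(p_0)\le w(B_0)+3\rho$.
\end{lemma}

\begin{proof}
The first claim holds because $p_0=2b'$. Definition~\ref{def:state} gives
$2a'(e)-2\le u_0(e)\le2a'(e)+1$ for every $e$. Thus
$\Phi_1(u_0)\le2a'(B_0)+\rho\le u_0(B_0)+3\rho$. Now add $\Phi_2(p_0)=p_0(B_0)$.
\end{proof}

\begin{invariant}[Winners Are Happy]\label{inv:happy}
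The set $S$ is independent in $\bM_1^u$.
\end{invariant}

\begin{invariant}[Item Prices]\label{inv:items}
The set $T$ is a $p$-maximum base of $M_2$ containing $S\cap E$. We have
$p(e)=p_0(e)$ for $e\in T\setminus S$, and $p(e)\le p_0(e)+d+1$ for
$e\in S\cap E$.
\end{invariant}

In the next two proofs, primes mark values after a round.

\begin{lemma}\label{lem:invariants}
Algorithm~\ref{alg:auction} maintains both invariants, and utilities never
increase.
\end{lemma}

\begin{proof}
Both invariants hold initially. The set $T'$ is independent in $M_2^p$ and
contains $A\cap E$, so $T'\cap Y=A\cap E$. By Lemma~\ref{lem:matroid}(a),
\begin{equation}\label{eq:items}
\Phi_2(p')=\Phi_2(p)+|A\cap E|=p'(T').
\end{equation}
Hence $T'$ is $p'$-maximum. Elements of $T'\setminus A$ belong to $T$, and
neither their prices nor their membership in $S$ change. An element
$e\in A\cap E$ lies in a $u$-maximum base, where it could be exchanged for
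$\bar e$. Thus $u(e)\ge u(\bar e)$. As $e\notin S$, this says
$p(e)\le p_0(e)+d$. Invariant~\ref{inv:items} follows.

On $A\cap E$, the new bonus cancels the price increase. The other elements of
$S'$ also keep their utilities, and no element outside $S'$ gains utility. Since
$S'\subseteq S\cup A$, Lemma~\ref{lem:matroid}(b) gives
Invariant~\ref{inv:happy}.
\end{proof}

\begin{lemma}\label{lem:rounds}
Algorithm~\ref{alg:auction} stops after at most $2d(d+1)$ rounds.
\end{lemma}

\begin{proof}
Define
\[
\Pi_{\rm items}=\Phi_2(p),\qquad \Pi_{\rm bidders}=\Phi_{\bM_1}(u).
\]
Consider a round, and let $k=\rho-|S|$. By~\eqref{eq:items}, $\Pi_{\rm items}$
rises by $|A\cap E|$.

Let $Z\subseteq E\cup\bE$ consist of the elements whose utility is unchanged in
this round. An element $x\in Z\setminus(S\cup A)$ is not in $Y$, so adding it to
$A$ would respect the condition on $M_2^p$. By maximality, $S\cup A$ spans $x$ in
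$\bM_1^u$. Therefore $Z$ has rank at most $|S|+|A|$ in $\bM_1^u$. Every utility
outside $Z$ drops by at least one, so Lemma~\ref{lem:matroid}(a) gives
\[
\Phi_{\bM_1}(u')\le\Phi_{\bM_1}(u+\one_Z)-\rho\le\Phi_{\bM_1}(u)-k+|A|.
\]
Thus $k$ is at most the sum of three quantities: the rise in $\Pi_{\rm items}$,
the drop in $\Pi_{\rm bidders}$, and $|A\cap\bE|$.

We bound their totals over all rounds. By Invariant~\ref{inv:items},
$\Pi_{\rm items}$ never exceeds $\Phi_2(p_0)+\rho(d+1)$. The potential
$\Pi_{\rm bidders}$ starts at $\Phi_1(u_0)$, and the outside options keep it at
least $\Phi_1(u_0)-\rho d$. An outside option never leaves $S$, so the terms
$|A\cap\bE|$ sum to at most $\rho$. The values of $k$ therefore sum to at most
$2\rho(d+1)$, and each exceeds $\rho/d$.
\end{proof}

\begin{lemma}\label{lem:output}
Algorithm~\ref{alg:auction} returns a state with deficit at most $5\rho/d$ and
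value at most $w(B_0)+4\rho$.
\end{lemma}

\begin{proof}
By Invariant~\ref{inv:happy} and (M1), $S\cap E$ is independent in $M_1^a$,
because deleting $\bE$ only shrinks the sets being contracted. So $S_1$ exists.
Also $a+b=w+\one_{S\cap E}$, and hence the output is a state.

Let $\delta=p-p_0\ge0$. Take a $u$-maximum base $\bar B$ of $\bM_1$ that contains
$S$. Replacing its outside options by their originals gives a base of $M_1$.
Therefore
\[
a(S_1)\le u(\bar B)\le\Phi_1(u_0)+\rho-\delta(S\cap E)-d\,|S\cap\bE|.
\]
By Invariant~\ref{inv:items}, $b(S_2)=p(T)\le\Phi_2(p_0)+\delta(S\cap E)$. Add
these inequalities and apply Observation~\ref{obs:dual} and Lemma~\ref{lem:warm}
to get
\[
w(B_0)\le\Psi\le w(B_0)+4\rho-d\,|S\cap\bE|.
\]
This bounds the value and shows $|S\cap\bE|\le4\rho/d$. The deficit bound follows
from $|S|\ge\rho-\rho/d$ and $S\cap E\subseteq S_1\cap S_2$.
\end{proof}

\begin{lemma}\label{lem:repair}
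Start Algorithm~\ref{alg:repair} from a state with deficit $F$ and value at most
$w(B_0)+4\rho$. Every iteration is well defined, preserves
Definition~\ref{def:state}, and lowers the deficit by one. If $\Delta_f$ is the
distance used at deficit $f$, then $\sum_{f=1}^Ff\Delta_f\le4\rho$.
\end{lemma}

\begin{proof}
Let $\Delta$ be any nonnegative integer that is at most the distance of every
sink, and let $\pi=\min\{\dist,\Delta\}$. The update preserves $a+b$. It changes
the length of an arc $(x,y)$ of either type to $\ell(x,y)+\pi(x)-\pi(y)$, which
is nonnegative. By (M2), both bases remain maximum. The value changes by
\[
\pi(S_1\setminus S_2)-\pi(S_2\setminus S_1)=-f\Delta.
\]
It cannot fall below $w(B_0)$, so some sink is at finite distance. When $\Delta$
is the least such distance, a shortest path to a nearest sink has length zero
after the update. A zero-length path without zero-length shortcuts then exists
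too.

List the type 1 arcs of that path in order as $(x_1,y_1),\dots,(x_k,y_k)$. Each
$S_1-x_i+y_i$ is a base of $M_1^a$. For $i<j$, the set $S_1-x_i+y_j$ is not,
since it would give a zero-length shortcut. By (M3) applied to $M_1^a$, the new
$S_1$ is an $a$-maximum base. The same argument applies to $S_2$, with the type 2
arcs listed in reverse order. In particular, the exchanges preserve the value.

Each interior vertex of the path either leaves both bases or enters both. Each of
the two ends leaves their symmetric difference. So the deficit drops by one.
Summing the changes in value proves the last claim.
\end{proof}

\subsection{Independence-Oracle Implementation}

\begin{lemma}\label{lem:cost}
Algorithm~\ref{alg:auction} makes $O(nd^2)$ independence queries. Under the
hypothesis of Lemma~\ref{lem:repair}, Algorithm~\ref{alg:repair} makes
$\tO(n(F+\sqrt\rho))$ independence queries in expectation.
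\end{lemma}

\begin{proof}
Suppose we know a $c$-maximum base $B$ of a matroid $M$, and $X$ is independent
in $M^c$. Let $e\notin X$ have weight $\lambda$. By (M1), $X+e$ is independent in
$M^c$ exactly when $B_{>\lambda}\cup X_\lambda\cup\{e\}$ is independent in $M$.
This is one query. In each round, we compute a $u$-maximum base of $\bM_1$
greedily, and we already know the $p$-maximum base $T$. Each of $A$, $Y$ and $T'$
then takes one scan with $O(n)$ queries, as does the final extension to $S_1$.
Lemma~\ref{lem:rounds} gives the first bound.

For $y\notin S_i$, the set $S_i+y$ contains a unique circuit of $M_i$. Hence some
$x\in X\cap S_i$ can be exchanged for $y$ if and only if $(S_i\setminus X)+y$ is
independent. So the exchange graph is a probe graph, at a cost of at most one
query per probe.

Apply the distance algorithm of Theorem~\ref{thm:search} with bounds
$0,1,2,4,\dots$ until a sink is reached. This determines $\Delta_f$ and $\pi$
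with $\tO(n\sqrt{\Delta_f+1})$ queries. Lemma~\ref{lem:path} below, applied to
the zero-length subgraph, supplies the path with $\tO(n)$ more. Finally,
Cauchy--Schwarz and Lemma~\ref{lem:repair} give
\[
\sum_{f=1}^F\sqrt{\Delta_f+1}
\le F+\Bigl(\sum_{f=1}^Ff\Delta_f\Bigr)^{1/2}
\Bigl(\sum_{f=1}^F\frac1f\Bigr)^{1/2}
=F+\tO(\sqrt\rho).\qedhere
\]
\end{proof}

Take $d=\lceil\rho^{1/3}\rceil$. By Lemmas~\ref{lem:output} and~\ref{lem:cost}, a
scale costs $\tO(n(d^2+\rho/d+\sqrt\rho))=\tO(nr^{2/3})$ queries. There are
$O(\log(rW))$ scales, which proves the first part of Theorem~\ref{thm:main}.

\subsection{Rank-Oracle Implementation}

Rank queries make a single bid cheap. We can therefore replace
Algorithm~\ref{alg:auction} by the sequential auction of~\cite{SI95,Tu22}. We
include its analysis because we also need a bound on the value.

\begin{lemma}\label{lem:rank}
A state with deficit at most $4\rho/d$ and value at most $w(B_0)+4\rho$ can be
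found with $\tO(nd)$ rank queries.
\end{lemma}

\begin{proof}
Start with $a=u_0$, $b=p_0$, $S_2=B_0$, and a greedy base $S_1$. Write
$\delta=b-p_0$. While some $e\in S_1\setminus S_2$ has $\delta(e)<d$, perform one
of two steps.
\begin{itemize}
\item If $a(e)+b(e)=w(e)$, increase $b(e)$ by one. Find an $x$ of least
$b$-weight such that $S_2-x+e$ is a base. If $x$ exists and $b(x)<b(e)$, make
this exchange.
\item Otherwise, decrease $a(e)$ by one. Find a $y\notin S_1$ of greatest
$a$-weight such that $S_1-e+y$ is a base. If $y$ exists and $a(y)>a(e)$, make
this exchange.
\end{itemize}
These are the standard updates of a maximum base after one weight changes, so we
always have a state. Both searches are binary searches over sorted candidates.
The first uses probes. In the second, a prefix $X$ contains a replacement exactly
when $(S_1-e)\cup X$ has rank $\rho$. The two steps alternate on each element, so
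there are $O(nd)$ steps.

No element ever enters $S_2\setminus S_1$, and hence $\delta$ vanishes on that
set. At termination, $\delta=d$ on $S_1\setminus S_2$. Since
$a\le u_0-\delta+\one_E$, we obtain
\[
w(B_0)\le\Psi\le\Phi_1(u_0)+\rho-\delta(S_1)+\Phi_2(p_0)+\delta(S_2)
\le w(B_0)+4\rho-d\,|S_1\setminus S_2|.\qedhere
\]
\end{proof}

With $d=\lceil\sqrt\rho\rceil$, Lemmas~\ref{lem:rank} and~\ref{lem:cost} bound
the cost of a scale by $\tO(n\sqrt r)$ rank queries. This proves the second part
of Theorem~\ref{thm:main}.

\section{A Near-Linear Search Algorithm for Probe Graphs}\label{sec:search}

We now prove Theorem~\ref{thm:search}. Matroids play no further role. Fix a probe
graph $G$ with separable nonnegative integer lengths.

One step of breadth-first search can cost $\Omega(N)$ probes even if it reaches a
single new vertex. However, if we know a good order of the vertices, $\tO(N)$
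probes suffice to follow every path that respects this order, regardless of its
length. The task is to find such an order.

\begin{definition}[Layout]
Given an ordered partition of $V$, an arc is \emph{backward} if its tail is in a
later part than its head. The partition is a \emph{layout} if no zero-length arc
is backward. Given a layout, $G^+$ is $G$ together with zero-length
\emph{virtual} arcs in both directions between any two vertices in the same part.
\end{definition}

\subsection{Algorithm Description}

Our procedures act on labels $g:V\to\mathbb Z\cup\{\infty\}$. They record every
arc that they identify.

\begin{itemize}
\item $\textsc{Relax}(P,Q)$ replaces each $g(y)$, for $y\in Q$, by the minimum of
$g(y)$ and all values $g(x)+\ell(x,y)$ over arcs $(x,y)$ of $G$ with $x\in P$. It
uses the labels from the start of the call.
\item A \emph{sweep} processes a sequence of disjoint parts, and has a
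\emph{handler} for single parts. If there is one part, it runs the handler.
Otherwise, let $P$ and $Q$ be the unions of the first and second halves of the
sequence. It sweeps the first half, calls $\textsc{Relax}(P,Q)$, and sweeps the
second half.
\item $\textsc{Explore}(U,t)$ assumes a layout and repeats two operations $t+1$
times. First, it sweeps the layout restricted to $U$, with the handler that sets
all labels in a part to their minimum. Second, it calls $\textsc{Relax}(U,U)$.
\end{itemize}

Algorithm~\ref{alg:decompose} uses a layout to produce a new ordered partition,
whose parts we call \emph{clusters}. For an integer parameter $h\ge1$, set
\[
L=\lfloor\log_{4/3}N\rfloor+1,\qquad R=4hL,\qquad
t_0=(\lceil\log_2N\rceil+1)R,\qquad s=\lceil8\ln(4N)\rceil.
\]
In a call on $U$, let $\Out(X,t)$ be the set of vertices at distance at most $t$
from $X$ in $G^+[U]$. Let $\In(X,t)$ be the corresponding set in the reverse
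graph.

\begin{algorithm}[htb]
\caption{$\textsc{Decompose}(U)$}\label{alg:decompose}
\begin{algorithmic}[1]
\State If $U=\emptyset$, return the empty sequence.
\State Draw $s$ independent uniform samples from $U$.\label{line:sample}
\State Call $x\in U$ \emph{out-light} if at most $s/2$ samples lie in
$\Out(x,t_0)$. Define \emph{in-light} likewise.
\State Let $H$ be the set of vertices of $U$ that are neither out-light nor
in-light.
\If{$|H|\ge|U|/3$}
\State Draw $\theta$ uniformly from $\{0,\dots,R-1\}$. Set $P=\Out(H,\theta)$ and
$Q=\In(H,\theta)$.
\State \Return $\textsc{Decompose}(U\setminus P)$, then the cluster $P\cap Q$,
then $\textsc{Decompose}(P\setminus Q)$.
\ElsIf{the set $X_0$ of out-light vertices has size at least $|U|/3$}
\For{$j=0,1,2,\dots$}
\If{$|\Out(X_j,(j+1)R)|\le3|U|/4$}
\State Draw $\theta$ uniformly from $\{jR,\dots,(j+1)R-1\}$. Set
$P=\Out(X_j,\theta)$.
\State \Return $\textsc{Decompose}(U\setminus P)$, then $\textsc{Decompose}(P)$.
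\EndIf
\State If $|X_j|=1$, restart from Line~\ref{line:sample}.
\State Split $X_j$ evenly in two. Let $X_{j+1}$ be the half with the larger ball
$\Out(\cdot,(j+1)R)$.
\EndFor
\Else
\State Run the preceding case with in-light vertices and in-balls, placing $P$
before $U\setminus P$.
\EndIf
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

\paragraph{Approach}
Suppose all backward arcs of the current order enter a set $K$. Give length one
to arcs entering $K$, and length zero to the rest. The order is then a layout, so
balls of polylogarithmic radius are cheap to compute, even if they contain very
long paths. These balls suffice for a low-diameter decomposition. The resulting
order never makes a zero-length arc backward, and it leaves a backward arc into
any given vertex of $K$ with probability at most $1/2$. Repeating this step
empties $K$.

\paragraph{Detailed Analysis}
The first lemma applies the binary search technique of~\cite{CLS19,Ngu19}.

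\begin{lemma}\label{lem:relax}
$\textsc{Relax}(P,Q)$ takes $O((|P|+|Q|)\log N)$ probes and identifies an arc
witnessing each decrease.
\end{lemma}

\begin{proof}
For type 1 arcs, sort $P$ by $g+\alpha_1$. For each $y\in Q$, binary search finds
the first vertex in this order that has a type 1 arc to $y$.

For type 2 arcs, scan $P$ in increasing order of $g+\alpha_2$. Maintain a set
$Q'$, initially $Q$. While the current vertex has a type 2 arc into $Q'$, find
one by binary search and remove its head from $Q'$. By separability, this is a
best type 2 arc into that head. There are at most $|Q|$ successful searches and
one unsuccessful probe per vertex of $P$.
\end{proof}

A sweep has recursion depth $O(\log N)$, and the calls at one depth involve
disjoint sets. This gives the cost in the next observation. The other claim
follows directly from the recursion.

\begin{observation}\label{obs:sweep}
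Apart from its handlers, a sweep over $U$ takes $O(|U|\log^2N)$ probes. If
$(x,y)$ is an arc from an earlier part to a later part, it is relaxed after the
part of $x$ is handled and before the part of $y$ is handled.
\end{observation}

\begin{lemma}\label{lem:explore}
$\textsc{Explore}(U,t)$ takes $O((t+1)|U|\log^2N)$ probes. Let $g_0$ be the
initial labels. If $G^+[U]$ has a path of length $\lambda\le t$ from $x$ to $y$,
then finally $g(y)\le g_0(x)+\lambda$. Every finite final label is an initial
label plus the length of a walk of recorded and virtual arcs in $U$.
\end{lemma}

\begin{proof}
By Observation~\ref{obs:sweep}, a sweep propagates labels along every path that
has no backward arc. The following relaxation covers one backward arc. Backward
arcs have length at least one, so the given path has at most $t$ of them. The
remaining claims follow from Lemma~\ref{lem:relax} and
Observation~\ref{obs:sweep}.
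\end{proof}

In particular, starting with label zero on $X$ and infinity elsewhere computes
$\Out(X,t)$. Reversing the graph and the layout computes $\In(X,t)$.

\begin{lemma}\label{lem:decompose}
Given a layout, $\textsc{Decompose}(V)$ takes $O(Nh\log^6N)$ probes in
expectation. Its output satisfies the following.
\begin{enumerate}
\item[(a)] Any two vertices in a cluster are joined in both directions by walks
of recorded and virtual arcs, of length at most $D=2t_0+2R=O(h\log^2N)$.
\item[(b)] For every vertex $y$ and integer $\lambda\ge0$, the probability that
some arc into $y$ of length at most $\lambda$ is backward is at most
$\lambda/(2h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
One of the three cases applies with a set of size at least $|U|/3$, since $H$ and
the two sets of light vertices cover $U$. We first bound the sizes of the
recursive calls. In the first case, $H\subseteq P\cap Q$, so both calls have at
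most $2|U|/3$ vertices.

In the out-light case, we claim $|\Out(X_j,jR)|\ge|U|/3$ for every $j$ reached.
This holds for $j=0$. If the loop continues past $j$, then
$|\Out(X_j,(j+1)R)|>3|U|/4$. This ball is the union of the balls of the two
halves, so the larger of those has more than $3|U|/8$ vertices. This proves the
claim. Hence the chosen set satisfies $|U|/3\le|P|\le3|U|/4$. The in-light case
is symmetric. Every recursive call therefore shrinks by a factor of at most
$3/4$, and each vertex takes part in at most $L$ calls.

Next we bound the cost. The loop has $j\le\lceil\log_2N\rceil$, so all radii are
at most $t_0$. A restart can only occur if a vertex is declared light although
its corresponding ball of radius $t_0$ has more than $3|U|/4$ vertices. By
Hoeffding's inequality and a union bound, this has probability at most
$2Ne^{-s/8}\le1/2$. To classify all vertices, it suffices to compute the in-ball
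and out-ball of each sample. An attempt thus computes $O(\log N)$ balls, at a
total cost of $O(|U|h\log^5N)$ by Lemma~\ref{lem:explore}. Summing over the $L$
levels proves the bound.

For (a), take $x,x'\in H$. More than half of the samples lie in $\Out(x,t_0)$,
and more than half lie in $\In(x',t_0)$. A common sample gives a walk from $x$ to
$x'$ of length at most $2t_0$. Each vertex of $P\cap Q$ has a walk to $H$ and a
walk from $H$ of length less than $R$. Lemma~\ref{lem:explore} supplies all these
walks using recorded and virtual arcs.

For (b), consider a call containing $y$, and condition on everything before
$\theta$ is drawn. An arc $(x,y)$ inside $U$ becomes backward in this call only
if it leaves the chosen out-ball or enters the chosen in-ball. Suppose its length
is at most $\lambda$, and let $X$ be the center set of the ball. With distances
in $G^+[U]$, the two events imply, respectively,
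\[
\dist(X,y)-\lambda\le\theta<\dist(X,y),\qquad
\dist(y,X)\le\theta<\dist(y,X)+\lambda.
\]
Neither condition depends on $x$, and each admits at most $\lambda$ values of
$\theta$. The probability in this call is at most $2\lambda/R$. Over the at most
$L$ calls containing $y$, it is at most $2\lambda L/R=\lambda/(2h)$.
\end{proof}

\subsection{Reachability Implementation}

\begin{theorem}\label{thm:scc}
With $O(N\log^7N)$ probes in expectation, we can find the strongly connected
components of $G$ in topological order, and record arcs that make each component
strongly connected.
\end{theorem}

\begin{proof}
We maintain an ordered partition and a set $K\subseteq V$ with two properties.
Every backward arc has its head in $K$. Any two vertices in the same part can
reach each other along recorded arcs of $G$. Initially, $K=V$ and the parts are
singletons.

While $K\ne\emptyset$, give each arc $(x,y)$ the length $\one_K(y)$. These
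lengths are separable, and the current partition is a layout for them. Replace
the partition by the output of $\textsc{Decompose}(V)$ with $h=1$. Each virtual
arc can be replaced by a walk of recorded arcs. Hence
Lemma~\ref{lem:decompose}(a) preserves the second property.

Replace $K$ by the set $K'$ of heads of the new backward arcs. To find it, give
the vertices of the $i$-th cluster the label $-i$, and call $\textsc{Relax}(V,V)$
with all lengths zero. The labels that decrease are exactly those of $K'$.

Apply Lemma~\ref{lem:decompose}(b) to each $y$ with $\lambda=\one_K(y)$. It shows
that the conditional expectation of $|K'|$ is at most $|K|/2$. Thus $K$ is
nonempty after $j$ iterations with probability at most $N2^{-j}$. The expected
number of iterations is $O(\log N)$, and each has conditional expected cost
$O(N\log^6N)$. At the end no arc is backward, and the vertices within a part are
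mutually reachable. So the parts are the strongly connected components.
\end{proof}

Give all arcs length zero and use this order as a layout. A call to
$\textsc{Explore}(V,0)$ now finds all vertices reachable from a given set, and
the recorded arcs contain paths to them. This proves the first part of
Theorem~\ref{thm:search}. Augmentation needs one more step.

\begin{lemma}\label{lem:path}
If $G$ has a path between two given disjoint sets, then such a path without
shortcuts can be found with $O(N\log^7N)$ probes in expectation.
\end{lemma}

\begin{proof}
Find a simple path $x_0,\dots,x_k$ as above, and let $P$ be its vertex set. Set
$g(x_i)=i$ and call $\textsc{Relax}(P,P)$ with all lengths zero. For every
$j\ge1$, this finds the earliest vertex of the path with an arc to $x_j$, and
that vertex precedes $x_j$. Follow these arcs back from $x_k$ to $x_0$. A
shortcut of the resulting path would contradict the choice of an earliest vertex.
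\end{proof}

\subsection{Shortest-Path Implementation}

Direct use of $\textsc{Explore}$ would take $\tO(N\Delta)$ probes. We save a
factor of $\sqrt\Delta$ by exploring a cluster only during the short range of
distances in which its labels are settled. The next theorem is the second part of
Theorem~\ref{thm:search}.

\begin{theorem}\label{thm:distances}
Given $X\subseteq V$ and an integer $\Delta\ge0$, we can compute
$\min\{\dist(X,y),\Delta+1\}$ for all $y$ with $\tO(N\sqrt{\Delta+1})$ probes in
expectation.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:scc} to the subgraph of zero-length arcs, and use its
ordered components as the layout. Virtual arcs now correspond to zero-length
paths in $G$, so $G^+$ and $G$ have the same distances. Let
$h=\lceil\sqrt{\Delta+1}\rceil$. Compute $\lceil\log_2N\rceil+1$ independent
decompositions with parameter $h$, at an expected cost of $\tO(Nh)$.

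Set $g=0$ on $X$ and $g=\infty$ elsewhere. In each phase
$j=0,1,\dots,\lceil\Delta/h\rceil$, first call $\textsc{Relax}(V,V)$. Then sweep
each decomposition with the following handler. A cluster $C$ is \emph{active} if,
at the moment it is handled,
\begin{equation}\label{eq:active}
(j-1)h-D<\min_{x\in C}g(x)\le jh.
\end{equation}
The handler calls $\textsc{Explore}(C,h)$, using the layout, if $C$ is active.
Otherwise it does nothing.

\emph{Cost.} Labels only decrease. If a cluster is active in phase $j$, it can be
active in a later phase $j'$ only if $(j'-1)h-D<jh$. So it is active in at most
$D/h+2=O(\log^2N)$ phases. All handlers together cost $\tO(Nh)$. The remaining
work costs $\tO(N)$ per phase. The total is
$\tO(N(h+\Delta/h))=\tO(N\sqrt{\Delta+1})$.

\emph{Correctness.} Write $\dist(y)=\dist(X,y)$. Finite labels are lengths of
walks from $X$, so $g\ge\dist$ throughout. For each $y$ with
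$\dist(y)\le\Delta$, fix a shortest path from $X$, independently of the
decompositions. Choose $j$ with $(j-1)h<\dist(y)\le jh$. Let $z$ be the first
vertex of the path with $\dist(z)>(j-1)h$, and let $P_y$ be the subpath from $z$
to $y$. Its length is less than $h$.

By Lemma~\ref{lem:decompose}(b) and a union bound over its arcs, $P_y$ has a
backward arc in a given decomposition with probability at most $1/2$. Hence, with
probability at least $1/2$, every $P_y$ has no backward arc in at least one of
the decompositions. Assume this event.

We show by induction on $j$ that $y$ has its correct label after phase $j$.
Either $z\in X$, or the predecessor of $z$ was settled in an earlier phase. In
both cases, $g(z)$ is correct after the first relaxation of phase $j$. Take a
decomposition in which $P_y$ has no backward arc. Then $P_y$ consists of
consecutive pieces in clusters of increasing index.

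Suppose the first vertex $x$ of a piece has its correct label when its cluster
$C$ is handled. Then $g(x)\le jh$. Moreover, Lemma~\ref{lem:decompose}(a) gives,
for every $x'\in C$,
\[
g(x')\ge\dist(x')\ge\dist(x)-D>(j-1)h-D.
\]
So $C$ is active, and Lemma~\ref{lem:explore} makes all labels on the piece
correct. By Observation~\ref{obs:sweep}, the first vertex of the next piece is
correct before its own cluster is handled. Continuing along $P_y$ settles $y$.

\emph{Verification.} Finish with one more call to $\textsc{Relax}(V,V)$. If it
lowers any label to a value at most $\Delta$, start again with new
decompositions. This does not happen under the event above, so the expected
number of attempts is at most two. If the test passes, induction along a shortest
path shows that every distance at most $\Delta$ is correct. Since $g\ge\dist$, we
can return $\min\{g,\Delta+1\}$.
\end{proof}

\end{document}
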